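\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Adversarially Robust Estimation of the Second Frequency Moment in Turnstile Streams with Near-Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear sketches estimate the second frequency moment $F_2$ of a data stream to relative error $\varepsilon$ with about $\varepsilon^{-2}$ counters. This guarantee requires the stream to be fixed in advance. When insertions and deletions may depend on earlier estimates, the stream can be steered toward vectors on which the sketch is biased. A recent algorithm tolerates such streams in space polynomial in $1/\varepsilon$ and $\log n$, where $n$ is the dimension, but it does not determine the dependence on $\varepsilon$. In this article, we show that $\varepsilon^{-2}\,\mathrm{polylog}(n/\varepsilon)$ bits suffice for streams of polynomial length, against computationally unbounded adversaries and without a random oracle. This matches, up to logarithmic factors, the lower bound for non-adaptive streams. We first construct a threshold test that corrects its own selection bias by reweighting a chain of samples. We then arrange such tests in layers, so that each reveals only about $\varepsilon^{-2}$ informative answers before it is replaced. The same dependence on $\varepsilon$ follows for robust point queries, $\ell_2$ heavy hitters and inner products.
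\end{abstract}

\section{Introduction}

Estimating the second frequency moment $F_2=\|x\|_2^2$ of a vector $x\in\mathbb Z^n$, presented as a stream of coordinate updates, is a basic task in data analysis with limited memory. The sketch of Alon et al.\ (1999) attains relative error $\varepsilon$ with $O(\varepsilon^{-2})$ counters. For $\varepsilon\ge n^{-1/2}$, every algorithm needs $\Omega(\varepsilon^{-2})$ bits (Woodruff, 2004), and the logarithmic factors are also understood (Kane et al., 2010). In many applications, however, the estimates influence the data that arrive later. An \emph{adversarially robust turnstile algorithm} must meet three requirements:
\begin{enumerate}
\item Tracking: an accurate estimate is reported after every update;
\item Deletions: updates may be positive or negative;
\item Adaptivity: each update may depend on all earlier estimates.
\end{enumerate}

A single low-dimensional linear sketch cannot meet all three, because an adversary can use the estimates to find a vector on which it fails (Hardt and Woodruff, 2013; Gribelyuk et al., 2025). General remedies pay for the number of times that $F_2$ changes by a factor $1+\varepsilon$. Sketch switching multiplies the space by this number (Ben-Eliezer et al., 2022b), and differential privacy multiplies it by its square root (Hassidim et al., 2022). Difference estimators refine both approaches (Woodruff and Zhou, 2021; Attias et al., 2023). In particular, Woodruff and Zhou (2021) obtained space $\varepsilon^{-2}\,\mathrm{polylog}(n/\varepsilon)$ for streams without deletions. With deletions, $F_2$ can change substantially at every step. These methods, and the dense--sparse trade-off of Ben-Eliezer et al.\ (2022a), then need space polynomial in the stream length.

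Gribelyuk et al.\ (2026) removed this polynomial dependence. Their estimator--corrector--learner framework keeps sketches of several ages and uses the errors detected by an old sketch to learn an approximation to the old part of the vector. It gives a robust turnstile algorithm with space $\mathrm{poly}(\varepsilon^{-1},\log n)$. To our knowledge this is the best available result. It is optimal up to a factor polynomial in $\varepsilon^{-1}\log n$, so it does not decide whether adaptivity raises the exponent of $1/\varepsilon$.

In this article, we prove that it does not. We first develop a bias-corrected threshold test that survives about $\varepsilon^{-2}$ informative answers with about $\varepsilon^{-2}$ samples. We then give a layered estimator that demands no more than this from any one sketch. The use of sketches of several ages, and of small learning steps along the current query, comes from Gribelyuk et al.\ (2026). Our layers differ in that each step moves two neighboring layers toward each other, which allows one weighted potential to control the whole hierarchy. Finally, we apply the estimator to point queries, heavy hitters and inner products.

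\section{Notation and assumptions}

The vector $x\in\mathbb Z^n$ starts at zero. An update $(i,\Delta)$ adds $\Delta$ to its $i$th coordinate, and $x^{(t)}$ denotes the vector after $t$ updates. We write $\|\cdot\|$ for the Euclidean norm. For a distribution $P$, a sample $S=(\omega_1,\ldots,\omega_s)$ and a function $h$, let
\[
Ph=\int h\,dP,\qquad Sh=\frac1s\sum_{i=1}^s h(\omega_i).
\]
The term ``power of two'' includes negative powers.

\begin{assumption}\label{a:stream}
There are at most $m$ updates, each with an integer $\Delta$ satisfying $|\Delta|\le M$. The numbers $n$, $m$ and $M$ are known.
\end{assumption}

\begin{assumption}\label{a:adv}
Each update is chosen by an adversary who sees all previous outputs. The adversary may be randomized and computationally unbounded, but does not see the memory or the random bits of the algorithm.
\end{assumption}

\begin{assumption}\label{a:space}
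The algorithm may draw fresh random bits at any time. Every bit that it reuses counts toward its space.
\end{assumption}

Assumptions~\ref{a:stream} and~\ref{a:adv} describe the standard model of Ben-Eliezer et al.\ (2022b), with no restriction on how often $F_2$ changes. Assumption~\ref{a:space} excludes a free random oracle. For accuracy $\varepsilon$ and failure probability $\delta$, we put
\[
\Lambda=\log\frac{nmM}{\varepsilon\delta}.
\]
Thus $\Lambda=O(\log n)$ when $m$, $M$, $1/\varepsilon$ and $1/\delta$ are polynomial in $n$.

\section{Review of sketches and the sparse vector technique}

Let $\omega\in\{-1,1\}^n$ have pairwise independent uniform coordinates. Then
\[
E\{\ip{\omega}{u}\ip{\omega}{v}\}=\ip uv .
\]
A sketch stores $\ip{\omega}{u}$ for several independent copies of $\omega$. These numbers are easy to maintain under coordinate updates and linear combinations. However, the identity above fails when $u$ and $v$ are selected using the same copies of $\omega$.

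Differential privacy limits this selection bias. A randomized function $T$ of a sample is $(\rho,\nu)$-private if
\[
\Pr\{T(S)\in E\}\le e^\rho\Pr\{T(S')\in E\}+\nu
\]
for every event $E$ and all samples $S,S'$ that differ in one entry. A real function of the sample has sensitivity $a$ if changing one entry changes its value by at most $a$. We use the following result (Dwork and Roth, 2014, Section 3.6).

\begin{lemma}[Sparse vector technique]\label{l:sparse}
Let $0<\rho\le1$ and $0<\nu,\beta<1/2$, and let $c,Q$ be positive integers. There is a mechanism that holds a sample $S$, receives adaptively chosen functions $f$ of sensitivity $a$, answers each with yes or no, and stops after $c$ answers yes. The record of its interaction with any analyst is $(\rho,\nu)$-private. With probability at least $1-\beta$, among its first $Q$ answers, yes implies $f(S)\ge-\theta$ and no implies $f(S)\le\theta$, where
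\[
\theta=C_0\,a\,\rho^{-1}\sqrt{c\log(1/\nu)}\,\log(2Q/\beta)
\]
and $C_0$ is an absolute constant. The mechanism stores a counter and one Laplace variable, and compares the latter with $f(S)$ plus a fresh Laplace variable.
\end{lemma}

In the usual application, accuracy $\alpha$ for population means requires $\rho$ of order $\alpha$. Supporting $K$ positive answers then takes about $\sqrt K/\alpha^2$ samples (Dwork et al., 2015; Bassily et al., 2016). Our estimator needs $K$ of order $\alpha^{-2}$, for which this bound is $\alpha^{-3}$. We avoid the extra factor by allowing a sample to become biased and then correcting it.

\section{Methods}

\subsection{The bias-corrected threshold test}\label{s:test}

Let $P$ be a distribution on a finite set $\Omega$. A query is a pair $(h,b)$ with $h:\Omega\to[-1,1]$ and $b\in\mathbb R$. The answer $\top$ is $\alpha$-correct if $Ph\ge b-\alpha$, and the answer $\bot$ is $\alpha$-correct if $Ph\le b+\alpha$. An analyst is \emph{$(K,Q)$-limited} if it asks at most $Q$ queries, and asks only while it has received fewer than $K$ answers $\top$.

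The test uses a chain of samples. The first sample proposes an answer and the others check it. When two neighboring samples disagree, both are reweighted. Combining reweighting with the sparse vector technique goes back to Hardt and Rothblum (2010), who reweight the data domain. Here the weights are placed on the samples and are bounded.

Let $K\ge2$ and $L=\lceil\log_2K\rceil$. Let $\tau$ be the largest power of two not exceeding $\min\{\alpha/(2L+2),\,2^{-L/2}\}$. Define
\[
\psi(u)=\begin{cases}u^2/2,&|u|\le1,\\ |u|-1/2,&|u|>1,\end{cases}
\qquad \varphi(u)=u+\psi(u).
\]
Then $\varphi'$ is $1$-Lipschitz, takes values in $[0,2]$, and satisfies $\varphi'(0)=1$.

Draw independent samples $S_0,\ldots,S_L$ from $P$, each of size $s$. Sample $S_\ell$ carries a function $g_\ell$, initially zero, and its own mechanism $\mathcal M_\ell$ from Lemma~\ref{l:sparse}. The privacy parameters and cutoffs are
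\[
\rho_\ell=2^{(L-\ell)/2}\rho_*,\qquad \rho_*=\frac{\tau}{40\sqrt{L+1}},\qquad
c_0=2^{L+1},\qquad c_\ell=2^{L-\ell}\quad(\ell\ge1).
\]
The values of $s$ and $\nu$ are fixed in Appendix B. For a query $(h,b)$, write
\[
v_\ell=S_\ell\{\varphi'(g_\ell)h\}-b,
\]
always evaluated at the current $g_\ell$. The query is answered as follows.
\begin{enumerate}
\item Submit $v_0$ to $\mathcal M_0$. Put $\sigma=1$ if it answers yes, and $\sigma=-1$ otherwise.
\item For $\ell=1,\ldots,L$, submit $-\sigma v_\ell-2\ell\tau$ to $\mathcal M_\ell$. At the first answer yes, make the \emph{correction}
\begin{equation}\label{e:corr}
g_{\ell-1}\leftarrow g_{\ell-1}-\frac{\sigma\tau}{2}h,\qquad
g_\ell\leftarrow g_\ell+\frac{\sigma\tau}{4}h,
\end{equation}
and return to Step 1.
\item If all answers in Step 2 are no, output $\top$ when $\sigma=1$ and $\bot$ when $\sigma=-1$.
\end{enumerate}
The test halts with failure if a mechanism reaches its cutoff, after making the correction that is then due. Only the values of $g_\ell$ on $S_\ell$ need to be stored.

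\begin{proposition}\label{p:test}
Let $0<\alpha,\beta<1/2$ and $\lambda=\log\{QK/(\alpha\beta)\}$. The parameters can be chosen so that the test uses $O\{\lambda^3(\lambda^2\alpha^{-2}+K)\}$ samples in total and has the following property. Against any $(K,Q)$-limited analyst, with probability at least $1-\beta$, it does not fail and all its answers are $\alpha$-correct.
\end{proposition}

Appendix B contains the proof. We next specialize the test to inner products. For a query $(u,v,b)$ with $u,v\in\mathbb R^n$, call $\top$ $\eta$-correct if $\ip uv\ge b-\eta$, and call $\bot$ $\eta$-correct if $\ip uv\le b+\eta$.

\begin{corollary}\label{c:ip}
Let $\eta\le1/2$ be a power of two and let $\lambda=\log\{QK/(\eta\beta)\}$. There is a test that uses $O\{\lambda^3(\lambda^4\eta^{-2}+K)\}$ sign vectors $\omega$, each described by $O\{\log(1/\eta)\log(2n)\}$ bits, and accesses $u,v$ only through $\ip\omega u$ and $\ip\omega v$. Against any $(K,Q)$-limited analyst, with probability at least $1-\beta$, it does not fail and it answers $\eta$-correctly every query with $\|u\|,\|v\|\le16$.
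\end{corollary}

\subsection{The layered estimator}\label{s:layer}

We first treat a single scale. An \emph{instance} follows a vector $x$ through arbitrary updates. At no more than $m$ moments, called \emph{rounds}, it is promised that $\|x\|\le1$ and must estimate $\|x\|^2$ up to an additive error. Put
\[
H=\lceil\log_2(5m)\rceil,\qquad F=128\eta^{-2},
\]
where $\eta$ is the largest power of two not exceeding $\varepsilon/(128H)$.

The instance is described by \emph{reference vectors} $W_j$ and \emph{anchors} $A_j$, for $2\le j\le H+1$, all initially zero. By convention, $W_1=A_1=x$ at all times. Define
\[
y_j=x-W_j,\qquad q_j=x-A_j,\qquad w_j=W_j-W_{j+1}=y_{j+1}-y_j,
\]
and
\[
d_j=\ip{w_j}{y_{j+1}+y_j-2q_j}=\ip{W_j-W_{j+1}}{2A_j-W_j-W_{j+1}}.
\]
Since $\|y_{j+1}\|^2-\|y_j\|^2=d_j+2\ip{w_j}{q_j}$ and $y_1=0$, we have
\begin{equation}\label{e:tel}
\|x\|^2=\sum_{j=1}^H\bigl(d_j+2\ip{w_j}{q_j}\bigr)
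\qquad\text{whenever }W_{H+1}=0 .
\end{equation}
For $j\ge2$, stream updates do not change $d_j$. The instance therefore stores an estimate of each $d_j$ and adjusts the reference vectors to keep $\ip{w_j}{q_j}$ small.

None of these vectors is stored explicitly. \emph{Layer} $j$, for $1\le j\le H$, holds a test from Corollary~\ref{c:ip}. It also holds the numbers $\ip\omega{y_i}$ and $\ip\omega{q_i}$ for every sign vector $\omega$ of that test and every $2\le i\le j+1$. Finally, it has a counter and an estimate $\hat d_j$, both initially zero. To \emph{touch} a layer means to increase its counter by one. There are two kinds of \emph{operations}.

A \emph{move} at layer $j\ge2$ with sign $\sigma$ sets
\begin{equation}\label{e:move}
W_j\leftarrow W_j-\frac{\sigma\eta}{8}q_j,\qquad
W_{j+1}\leftarrow W_{j+1}+\frac{\sigma\eta}{16}q_j,
\end{equation}
and touches layers $j-1$, $j$ and $j+1$.

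A \emph{reset} of layer $j$ sets $W_i=A_i=x$ for $2\le i\le j+1$. It gives layers $1,\ldots,j$ fresh independent tests, sets their counters and estimates to zero, and touches layer $j+1$.

All sketches can be maintained. A stream update is added to every $y_i$ and $q_i$ with $i\ge2$. A move adds multiples of $q_j$ to $y_j$ and $y_{j+1}$, and each layer that sketches either of these also sketches $q_j$. A reset makes $y_i=q_i=0$ for $i\le j+1$, so the fresh tests start from zero vectors.

A round begins by touching layer 1 and then proceeds as follows. All queries concerning index $j$ are sent to the test of layer $j$.
\begin{enumerate}
\item While some counter equals $F$, reset the highest layer with this property.
\item For $j=1,\ldots,H$, ask $(y_{j+1},y_{j+1},10)$. At the first $\top$, reset layer $j$ and return to Step 1.
\item For $j=2,\ldots,H$ and $\sigma=\pm1$, ask $(\sigma w_j,q_j,2\eta)$. At the first $\top$, move at layer $j$ with sign $\sigma$ and return to Step 1.
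\item For every layer touched since $\hat d_j$ was last set, recompute $\hat d_j$ by bisection. Start from $[-256,256]$, compare $d_j$ with the midpoint, and keep the upper half on $\top$ and the lower half on $\bot$. After $b_*=\log_2(512/\eta)$ comparisons, let $\hat d_j$ be the midpoint of the remaining interval. Output $\sum_j\hat d_j$.
\end{enumerate}
The instance halts with failure if a test fails, if an operation takes place at layer $H$, or if the number of operations exceeds $3m$. Its tests use
\[
K=(b_*+2)F,\qquad Q=(b_*+15)m .
\]

To obtain relative error, let $R_{\max}$ be the least power of two that is at least $mM$. For each $R\in\{1,2,4,\ldots,R_{\max}\}$, maintain an independent instance on $x/R$. After each update, run a round for $R=R_{\max},R_{\max}/2,\ldots$ in turn, until some output $e$ is at least $1/8$. Report $\hat F_t=R^2e$ for that $R$. If no output reaches $1/8$, report $\hat F_t=0$.

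\begin{theorem}\label{t:main}
Let $0<\varepsilon,\delta<1/2$. Under Assumptions \ref{a:stream}--\ref{a:space}, the layered estimator can be implemented with $O(\varepsilon^{-2}\Lambda^{13})$ bits of memory so that, with probability at least $1-\delta$,
\[
\bigl|\hat F_t-\|x^{(t)}\|^2\bigr|\le\varepsilon\|x^{(t)}\|^2\qquad\text{for every }t\le m .
\]
\end{theorem}

Theorem~\ref{t:main} is proved in Appendix C.

The lower bound of Woodruff (2004) already holds for non-adaptive streams without deletions. Hence, for polynomially bounded parameters and $\varepsilon\ge n^{-1/2}$, Theorem~\ref{t:main} determines the space complexity of robust $F_2$ estimation up to a factor polylogarithmic in $n$. It extends the $\varepsilon^{-2}$ dependence of Woodruff and Zhou (2021) to arbitrary deletions, and it replaces the polynomial in $1/\varepsilon$ of Gribelyuk et al.\ (2026) by the optimal one. There is no conflict with the attacks on linear sketches, because our sketches are renewed during the stream and are applied to vectors that depend on its history.

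\section{Applications}

The usual sketches for point queries and heavy hitters are also vulnerable to adaptive inputs (Cohen et al., 2022). Since Theorem~\ref{t:main} allows arbitrary adaptive deletions, these tasks reduce to it by means of temporary updates.

\begin{corollary}\label{c:app}
Under Assumptions \ref{a:stream}--\ref{a:space}, each of the following tasks can be solved after every update with $\varepsilon^{-2}\Lambda^{O(1)}$ bits and total failure probability $\delta$:
\begin{enumerate}
\item estimating all coordinates of $x$, one at a time, within $\varepsilon\|x\|$;
\item listing all $i$ with $|x_i|\ge\varepsilon\|x\|$ and no $i$ with $|x_i|\le\varepsilon\|x\|/2$, when $x\neq0$;
\item estimating $\ip x{x'}$ within $\varepsilon\|x\|\|x'\|$, for two vectors updated by the same adversary.
\end{enumerate}
\end{corollary}

\begin{proof}
Use Theorem~\ref{t:main} with accuracy $\varepsilon_0=\varepsilon/20$. Zero vectors are recognized exactly, so assume that the vectors are nonzero. Let $a$ be the estimate of $\|x\|^2$ and put $r=\lceil\sqrt a\,\rceil$. Then $0.9\|x\|\le r\le2.1\|x\|$.

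For Task 1, make the temporary updates $(i,r)$, $(i,-2r)$ and $(i,r)$. The first two yield estimates $a_\pm$ of $\|x\pm re_i\|^2$, where $e_i$ is the $i$th coordinate vector. The estimate $\hat x_i=(a_+-a_-)/(4r)$ satisfies
\[
|\hat x_i-x_i|\le\varepsilon_0\frac{\|x\|^2+r^2}{2r}\le2\varepsilon_0\|x\|=\frac{\varepsilon}{10}\|x\| .
\]
The enlarged stream is still adaptive in the sense of Assumption~\ref{a:adv}. It has length at most $(3n+1)m$ and updates of size at most $5mM$, which changes $\Lambda$ by a constant factor. For Task 2, list the indices with $|\hat x_i|\ge\frac34\varepsilon\sqrt a$.

For Task 3, let $J=\lceil\log_2(mM)\rceil+1$. Track the norms of $x$, $x'$ and $2^Jx\pm2^{J+j}x'$ for all $|j|\le J$, dividing the failure probability among the copies. The first two estimates identify a $j$ with $2^j\|x'\|/\|x\|\in[1/2,2]$. Polarization then estimates $\ip x{x'}$ with error at most
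\[
\frac{\varepsilon_0}{2}\bigl(2^{-j}\|x\|^2+2^j\|x'\|^2\bigr)\le2\varepsilon_0\|x\|\|x'\| .\qedhere
\]
\end{proof}

The dependence on $\varepsilon$ in Task 2 is optimal even for non-adaptive streams (Jowhari et al., 2011).

\section{Discussion}

We have shown that adaptive insertions and deletions increase the space needed to estimate $F_2$ by at most a polylogarithmic factor. Both parts of the construction rest on one device. When two neighboring members of a chain disagree, they are moved in opposite directions, with step sizes inversely proportional to geometric weights. The unknown part of the error cancels in a weighted potential, and the number of disagreements decays geometrically along the chain. The last member then never has to be corrected.

Some questions remain. First, we have not optimized the exponent $13$, and the exact logarithmic cost of robustness is undetermined. Second, identity~\eqref{e:tel} and the potential use the Euclidean inner product, so the method gives no corresponding bound for other frequency moments. Finally, our results concern space. In particular, the heavy hitters procedure scans all coordinates, and a fast version with the same space would be useful.

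\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Alon, N., Matias, Y. and Szegedy, M. (1999). The space complexity of approximating the frequency moments. \emph{Journal of Computer and System Sciences} \textbf{58}, 137--147.
\item Attias, I., Cohen, E., Shechner, M. and Stemmer, U. (2023). A framework for adversarial streaming via differential privacy and difference estimators. \emph{Proceedings of ITCS}.
\item Bassily, R., Nissim, K., Smith, A., Steinke, T., Stemmer, U. and Ullman, J. (2016). Algorithmic stability for adaptive data analysis. \emph{Proceedings of STOC}.
\item Ben-Eliezer, O., Eden, T. and Onak, K. (2022a). Adversarially robust streaming via dense--sparse trade-offs. \emph{Proceedings of SOSA}.
\item Ben-Eliezer, O., Jayaram, R., Woodruff, D.P. and Yogev, E. (2022b). A framework for adversarially robust streaming algorithms. \emph{Journal of the ACM} \textbf{69}(2).
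\item Cohen, E., Lyu, X., Nelson, J., Sarl\'os, T., Shechner, M. and Stemmer, U. (2022). On the robustness of CountSketch to adaptive inputs. \emph{Proceedings of ICML}.
\item Dwork, C., Feldman, V., Hardt, M., Pitassi, T., Reingold, O. and Roth, A. (2015). Generalization in adaptive data analysis and holdout reuse. \emph{Advances in Neural Information Processing Systems} \textbf{28}.
\item Dwork, C. and Roth, A. (2014). The algorithmic foundations of differential privacy. \emph{Foundations and Trends in Theoretical Computer Science} \textbf{9}, 211--407.
\item Feldman, V. and Steinke, T. (2017). Generalization for adaptively-chosen estimators via stable median. \emph{Proceedings of COLT}.
\item Gribelyuk, E., Lin, H., Woodruff, D.P., Yu, H. and Zhou, S. (2025). Lifting linear sketches: optimal lower bounds and adversarial robustness. \emph{Proceedings of STOC}.
\item Gribelyuk, E., Lin, H., Woodruff, D.P., Yu, H. and Zhou, S. (2026). Adversarial robustness on insertion-deletion streams. \emph{Proceedings of STOC}.
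\item Hardt, M. and Rothblum, G.N. (2010). A multiplicative weights mechanism for privacy-preserving data analysis. \emph{Proceedings of FOCS}.
\item Hardt, M. and Woodruff, D.P. (2013). How robust are linear sketches to adaptive inputs? \emph{Proceedings of STOC}.
\item Hassidim, A., Kaplan, H., Mansour, Y., Matias, Y. and Stemmer, U. (2022). Adversarially robust streaming algorithms via differential privacy. \emph{Journal of the ACM} \textbf{69}(6).
\item Jowhari, H., Sa\u{g}lam, M. and Tardos, G. (2011). Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. \emph{Proceedings of PODS}.
\item Jung, C., Ligett, K., Neel, S., Roth, A., Sharifi-Malvajerdi, S. and Shenfeld, M. (2020). A new analysis of differential privacy's generalization guarantees. \emph{Proceedings of ITCS}.
\item Kane, D.M., Nelson, J. and Woodruff, D.P. (2010). On the exact space complexity of sketching and streaming small norms. \emph{Proceedings of SODA}.
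\item Woodruff, D.P. (2004). Optimal space lower bounds for all frequency moments. \emph{Proceedings of SODA}.
\item Woodruff, D.P. and Zhou, S. (2021). Tight bounds for adversarially robust streams and sliding windows via difference estimators. \emph{Proceedings of FOCS}.
\end{list}

\appendix

\section{A multiplicative bound on selection bias}

This appendix bounds the bias of a privately selected function in proportion to its size. Bounds of this type appear in Feldman and Steinke (2017), and the idea of conditioning on the output is used by Jung et al.\ (2020). We prove the form that we need.

\begin{lemma}[Selection bias]\label{l:bias}
Let $S=(\omega_1,\ldots,\omega_s)$ be an independent sample from $P$. Let $T$ be $(\rho,\nu)$-private in $S$, with $0<\rho\le1$ and $\nu\le\beta/(4s)$. Let $\zeta:\Omega\to[-B,B]$ be a function determined by $T$. Then, with probability at least $1-2\beta$,
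\[
S\zeta\le P\zeta+5\rho\,P|\zeta|+\frac{B\{1+\ln(1/\beta)\}}{\rho s}.
\]
\end{lemma}

\begin{proof}
Put $\theta=\rho/B$ and $\xi=e^{\theta\zeta}-1$. Since $|\theta\zeta|\le\rho\le1$,
\[
|\xi|\le2,\qquad |\xi|\le2\theta|\zeta|,\qquad \xi\le\theta\zeta+\rho\theta|\zeta| .
\]
Let $\mathcal F_i$ be generated by $T,\omega_1,\ldots,\omega_i$, and define
\[
\mu_i=E\{\xi(\omega_i)\mid\mathcal F_{i-1}\},\qquad
\mu=e^\rho P\xi_+-e^{-\rho}P\xi_- .
\]
The inequalities above give
\begin{equation}\label{e:mu}
\mu\le P\xi+2\rho P|\xi|\le\theta\,(P\zeta+5\rho P|\zeta|).
\end{equation}

Let $\omega'$ be an independent draw from $P$, and let $T'$ be the output on the sample with $\omega_i$ replaced by $\omega'$. The triple $(T,\omega_{<i},\omega')$ has the same law as $(T',\omega_{<i},\omega_i)$. By privacy, every function $Z$ with values in $[0,2]$ therefore satisfies
\[
e^{-\rho}EZ(T,\omega_{<i},\omega')-2\nu\le EZ(T,\omega_{<i},\omega_i)\le e^{\rho}EZ(T,\omega_{<i},\omega')+2\nu .
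\]
The event $\{\mu_i>\mu\}$ belongs to $\mathcal F_{i-1}$. Apply the upper bound to $\xi_+1\{\mu_i>\mu\}$ and the lower bound to $\xi_-1\{\mu_i>\mu\}$. Subtraction gives $E(\mu_i-\mu)_+\le4\nu$. By Markov's inequality, $\sum_i\mu_i\le s\mu+1$ except with probability $4s\nu\le\beta$.

Next, $(1+\mu_i)e^{-\mu_i}\le1$, so the products $\prod_{i\le k}\{1+\xi(\omega_i)\}e^{-\mu_i}$ form a nonnegative supermartingale starting at one. Hence, except with probability $\beta$,
\[
\theta\sum_i\zeta(\omega_i)\le\sum_i\mu_i+\ln(1/\beta).
\]
Combining these two events with \eqref{e:mu} and dividing by $\theta s$ proves the lemma.
\end{proof}

\section{Validity of the threshold test}

\begin{proof}[Proof of Proposition \ref{p:test}]
Put
\[
\beta_0=\frac{\beta}{3(L+1)+4Q},\qquad \lambda_0=1+\ln(1/\beta_0),\qquad
s=\Bigl\lceil\frac{C_1\lambda^{3/2}}{\tau\rho_*}\Bigr\rceil,\qquad \nu=\frac{\beta_0}{4s},
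\]
where $C_1$ is a large absolute constant. The quantities $L$, $\lambda_0$ and $\log(1/\nu)$ are $O(\lambda)$, and $\tau^{-2}=O(L^2\alpha^{-2}+K)$. Thus $(L+1)s$ has the stated order. We may assume that $s\ge128\lambda_0/(\tau\rho_*)$. Also, $\rho_\ell\le2^{L/2}\tau/40\le1/40$ for every $\ell$.

\medskip\noindent\textbf{Step 1}: \emph{Privacy and accuracy of the mechanisms.}
Let $T$ record all queries and all answers of the mechanisms. The functions $g_\ell$ are determined by $T$. Sample $S_\ell$ influences the interaction only through $\mathcal M_\ell$, so the analyst and the other samples together act as an adaptive analyst for $\mathcal M_\ell$. Each $v_\ell$ has sensitivity $4/s$. By Lemma~\ref{l:sparse}, $T$ is $(\rho_\ell,\nu)$-private in $S_\ell$.

There are at most $\sum_{\ell\ge1}c_\ell<2^L$ corrections, so each mechanism receives at most $Q+2^L$ questions. Since $\sqrt{c_\ell}/\rho_\ell\le\sqrt2/\rho_*$, its error in Lemma~\ref{l:sparse} is $O\{\lambda^{3/2}/(s\rho_*)\}$, except with probability $\beta_0$. This error is at most $\tau/2$ when $C_1$ is large enough.

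From now on, $g_\ell$ without qualification denotes its final value. The cutoffs and \eqref{e:corr} imply $|g_\ell|\le2^{L-\ell}\tau/2$. Because $|\varphi(u)|\le2|u|$, we have $|\varphi(g_\ell)|\le2^{L-\ell}\tau$. Apply Lemma~\ref{l:bias} to $-\varphi(g_\ell)$ on $S_\ell$ for each $\ell$. Apply it also to $\pm h$ on $S_L$ for each of the $Q$ queries, taking $h=0$ for a query that is never asked. With probability at least $1-\beta$, all these bounds hold and all mechanisms have error at most $\tau/2$. We work on this event.

\medskip\noindent\textbf{Step 2}: \emph{Each correction decreases a potential.}
At any moment, let
\[
\Psi=\sum_{\ell=0}^L2^\ell S_\ell\varphi(g_\ell),
\]
using the current functions. Initially $\Psi=0$. Suppose that $\mathcal M_\ell$ triggers a correction. Its answer gives $\sigma v_\ell\le-2\ell\tau+\tau/2$. The preceding answer of $\mathcal M_{\ell-1}$ gives $\sigma v_{\ell-1}\ge-2(\ell-1)\tau-\tau/2$, including when $\ell=1$. Thus $\sigma(v_{\ell-1}-v_\ell)\ge\tau$.

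Since $\varphi(u+d)\le\varphi(u)+\varphi'(u)d+d^2/2$, the correction changes $\Psi$ by at most
\[
2^\ell\Bigl\{-\frac{\tau}{4}\,\sigma(v_{\ell-1}-v_\ell)+\frac{3\tau^2}{32}\Bigr\}\le-\frac{2^\ell\tau^2}{8}.
\]
Consequently, if some $\mathcal M_\ell$ with $\ell\ge1$ reaches its cutoff $2^{L-\ell}$, the final potential satisfies
\begin{equation}\label{e:upper}
\Psi\le-2^L\tau^2/8 .
\end{equation}

\medskip\noindent\textbf{Step 3}: \emph{The potential cannot become that negative.}
For $0\le a\le1$ and all $u$, we have $\psi(u)-a|u|\ge-a^2/2$. Lemma~\ref{l:bias} therefore yields
\begin{align*}
S_\ell\varphi(g_\ell)
&\ge Pg_\ell+P\{\psi(g_\ell)-10\rho_\ell|g_\ell|\}-\frac{2^{L-\ell}\tau\lambda_0}{\rho_\ell s}\\
&\ge Pg_\ell-50\rho_\ell^2-\frac{2^{L-\ell}\tau\lambda_0}{\rho_\ell s}.
\end{align*}
Every correction preserves the identity $\sum_\ell2^\ell g_\ell=0$. The terms $Pg_\ell$ thus cancel in the weighted sum. Using $\sum_\ell2^{-(L-\ell)/2}\le4$, we obtain
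\[
\Psi\ge-50(L+1)2^L\rho_*^2-\frac{4\cdot2^L\tau\lambda_0}{\rho_*s}
\ge-\frac{2^L\tau^2}{32}-\frac{2^L\tau^2}{32}.
\]
This contradicts \eqref{e:upper}, so no mechanism with $\ell\ge1$ reaches its cutoff.

Each answer yes of $\mathcal M_0$ begins a pass that ends in a correction or in the output $\top$. There are fewer than $2^L+K\le c_0$ such passes. Hence $\mathcal M_0$ does not reach its cutoff either, and the test does not fail.

\medskip\noindent\textbf{Step 4}: \emph{Correctness of the answers.}
Since $c_L=1$, the mechanism $\mathcal M_L$ never answers yes, and $g_L=0$ throughout. Whenever the test answers a query, we therefore have $\sigma(S_Lh-b)\ge-2L\tau-\tau/2$. Lemma~\ref{l:bias} also gives
\[
|S_Lh-Ph|\le5\rho_*+\frac{\lambda_0}{\rho_*s}\le\tau .
\]
It follows that $\sigma(Ph-b)\ge-(2L+2)\tau\ge-\alpha$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ip}]
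Let $k$ be the least positive integer power of two with $1024k2^{-k}\le\eta$, so that $k=O\{\log(1/\eta)\}$. Let $P$ be a distribution of $2k$-wise independent uniform signs. The standard construction from polynomials over a field of characteristic two has seeds of $O\{k\log(2n)\}$ bits.

The moments of $\ip\omega u$ up to order $2k$ agree with those for independent signs. Hence
\[
E\ip\omega u^{2k}\le(2k-1)!!\,\|u\|^{2k}\le k^k\|u\|^{2k}.
\]
For $X=\ip\omega u\ip\omega v$ and $\|u\|,\|v\|\le16$, the Cauchy--Schwarz inequality gives $E|X|^k\le(256k)^k$. Put $\Gamma=512k$, and let $h$ be $X/\Gamma$ truncated to $[-1,1]$. Then
\[
|\Gamma Ph-\ip uv|\le E(|X|-\Gamma)_+\le\frac{E|X|^k}{\Gamma^{k-1}}\le\Gamma2^{-k}\le\frac\eta2 .
\]
Now answer $(u,v,b)$ by applying Proposition~\ref{p:test} to $(h,b/\Gamma)$, with $\alpha=\eta/(2\Gamma)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We first analyze one instance deterministically. Call a test \emph{sound} if it does not fail and answers $\eta$-correctly every query with $\|u\|,\|v\|\le16$. In Lemmas~\ref{l:norm}--\ref{l:acc}, we assume that all tests of the instance are sound and that $\|x\|\le1$ at each round. References to steps concern the round described in Section~\ref{s:layer}.

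\begin{lemma}[Bounded queries]\label{l:norm}
During every round, $\|q_j\|\le2$ and $\|y_j\|\le6$ for all $j$. All queries involve vectors of norm at most $16$, so all answers are $\eta$-correct.
\end{lemma}

\begin{proof}
Each anchor is zero or the value of $x$ at some round, so $\|q_j\|\le2$. For $y_j$, we use induction along the execution. Initially all these vectors are zero. If their norms are at most $6$, then the answers in Step 2 are correct. Completing Step 2 without an answer $\top$ therefore certifies that $\|y_j\|\le\sqrt{11}$ for all $j$.

This certificate holds just before each move and at the end of each round. A move changes each $y_j$ by a vector of norm at most $\eta/4$. The updates between two rounds change it by a vector of norm at most $2$. A reset only replaces some of the $y_j$ by zero. Thus the bound $6$ is preserved.

In Steps 3 and 4, we have $\|w_j\|\le2\sqrt{11}$ and $\|y_{j+1}+y_j-2q_j\|\le2\sqrt{11}+4$. Both bounds are below $16$.
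\end{proof}

\begin{lemma}[Number of operations]\label{l:count}
The instance performs at most $3m$ operations, and none at layer $H$. In particular, it does not fail and every round terminates.
\end{lemma}

\begin{proof}
Consider any moment of the execution, up to and including a possible halting operation. Let $N_j$ count the moves at layer $j$. Let $C_j$ and $D_j$ count its resets in Steps 1 and 2, respectively. Counts with indices outside $\{1,\ldots,H\}$ are zero. Write
\[
\mathcal N=\sum_j2^jN_j,\qquad \mathcal C=\sum_j2^jC_j,\qquad \mathcal D=\sum_j2^jD_j,
\qquad \Phi=\sum_{j=2}^{H+1}2^j\|W_j\|^2 .
\]
The potential $\Phi$ starts at zero, is nonnegative, and is unaffected by stream updates.

Before a move at layer $j$, the test certifies that $\sigma\ip{w_j}{q_j}\ge\eta$. Put $c=\eta/16$. By \eqref{e:move}, the change in $\Phi$ is
\[
2^j\bigl\{-4c\sigma\ip{W_j-W_{j+1}}{q_j}+6c^2\|q_j\|^2\bigr\}
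\le2^j\Bigl(-\frac{\eta^2}4+\frac{3\eta^2}{32}\Bigr)\le-\frac{2^j\eta^2}{8}.
\]

After a reset of layer $j$, the affected terms of $\Phi$ sum to at most $\sum_{i=2}^{j+1}2^i\le4\cdot2^j$. A reset in Step 1 thus increases $\Phi$ by at most $4\cdot2^j$. Before a reset in Step 2, we have $\|y_{j+1}\|\ge3$, and hence $\|W_{j+1}\|\ge2$. The old term $2^{j+1}\|W_{j+1}\|^2$ is then at least $8\cdot2^j$, so this reset decreases $\Phi$ by at least $4\cdot2^j$. Summing over all operations gives
\begin{equation}\label{e:pot}
\frac{\eta^2}{8}\mathcal N+4\mathcal D\le4\mathcal C .
\end{equation}

On the other hand, each reset of layer $j$ in Step 1 uses up $F$ touches of that layer. Listing the sources of touches, we find
\[
FC_j\le N_{j-1}+N_j+N_{j+1}+C_{j-1}+D_{j-1}+m\,1\{j=1\}.
\]
Multiply by $2^j$, sum over $j$, and apply \eqref{e:pot}. This gives
\[
F\mathcal C\le\frac72\mathcal N+2\mathcal C+2\mathcal D+2m\le\bigl(112\eta^{-2}+4\bigr)\mathcal C+2m .
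\]
Since $F=128\eta^{-2}$ and $\eta\le1/2$, it follows that $\mathcal C\le2\eta^2m/15$. Using \eqref{e:pot} once more,
\[
\mathcal N+\mathcal C+\mathcal D\le\bigl(32\eta^{-2}+2\bigr)\mathcal C<5m\le2^H .
\]
Every operation contributes at least $2$ to the left side, and an operation at layer $H$ would contribute $2^H$. Both claims follow.
\end{proof}

\begin{lemma}[Additive accuracy]\label{l:acc}
The output of every round differs from $\|x\|^2$ by at most $8H\eta\le\varepsilon/16$.
\end{lemma}

\begin{proof}
In Step 4, we have $|d_j|\le256$. Throughout the bisection, $d_j$ lies within $\eta$ of the current interval. The final interval has length $\eta$, so a recomputed estimate has error at most $3\eta/2$.

The value of $d_j$ depends only on $W_j$, $W_{j+1}$ and $A_j$. These can change through a move at layer $j-1$, $j$ or $j+1$, through a reset of a layer $i\ge j-1$, or, when $j=1$, through updates between rounds. A reset with $i\ge j$ makes $d_j=\hat d_j=0$. In every other case, layer $j$ is touched before the next output. Thus $|\hat d_j-d_j|\le3\eta/2$ for all $j$ at the end of the round.

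The last pass through Step 3 certifies that $|\ip{w_j}{q_j}|\le3\eta$ for $j\ge2$, and $q_1=0$. By Lemma~\ref{l:count}, $W_{H+1}=0$. Identity~\eqref{e:tel} now bounds the error by $H(3\eta/2+6\eta)\le8H\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We verify soundness, relative accuracy and the space bound in turn.

\medskip\noindent\textbf{Step 1}: \emph{All tests are sound with high probability.}
The following counts hold whether or not any answer is correct. No counter exceeds $F$, because an operation touches each layer at most once and the highest full layer is reset before any further query.

During its lifetime, a test gives at most one answer $\top$ to the norm queries, since it is then replaced. It gives at most $F$ answers $\top$ that cause moves, since each touches its layer. It performs at most $F$ bisections, since each follows a touch. Its total number of answers $\top$ is therefore at most $1+F+b_*F<K$.

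Because of the halting rule, an instance makes at most $5m$ passes through the norm and move queries. Each pass sends at most three queries to a given test, and the bisections send at most $b_*m$ in total. Thus each test receives at most $Q$ queries.

The vectors $W_j$, $A_j$ and $x$ are determined by the stream and by the answers of the tests. The sign vectors of a test, and the sketches computed from them, affect the rest of the execution only through its answers. Hence, conditionally on the history at its creation, the adversary and all other components form a $(K,Q)$-limited analyst that is independent of its internal randomness. Corollary~\ref{c:ip} applies.

There are $J=1+\log_2R_{\max}$ instances, and each creates at most $H(3m+2)$ tests. Take $\beta=\delta/\{2JH(3m+2)\}$. With probability at least $1-\delta/2$, all tests are sound.

\medskip\noindent\textbf{Step 2}: \emph{Relative accuracy.}
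Work on this event and use induction over the rounds of all instances. The promise $\|x\|\le R$ always holds for $R=R_{\max}$. Suppose that it holds for $R$, and let $e$ be the output. By Lemma~\ref{l:acc},
\[
\bigl|e-\|x\|^2/R^2\bigr|\le\varepsilon/16\le1/32 .
\]
If $e<1/8$, then $\|x\|^2<R^2/4$. This establishes the promise for $R/2$; when $R=1$, it shows that the integer vector $x$ is zero. If $e\ge1/8$, then $\|x\|^2\ge3R^2/32$, and
\[
\bigl|R^2e-\|x\|^2\bigr|\le\frac{\varepsilon R^2}{16}\le\varepsilon\|x\|^2 .
\]

\medskip\noindent\textbf{Step 3}: \emph{Space.}
We have $H,J=O(\Lambda)$, $\eta^{-2}=O(\varepsilon^{-2}\Lambda^2)$ and $K=O(\eta^{-2}\Lambda)$. The parameter $\lambda$ in Corollary~\ref{c:ip} is $O(\Lambda)$. Each test therefore uses $O(\eta^{-2}\Lambda^7)$ sign vectors, and $JH=O(\Lambda^2)$ tests exist at any one time.

In the instance for scale $R$, each $q_j$ is $1/R$ times an integer vector of $\ell_1$ norm at most $mM$. Each $y_j$ is $q_j$ plus at most $3m+1$ vectors of this form, with coefficients $\pm\eta/8$ or $\pm\eta/16$. Thus every sketch entry is an integer multiple of $\eta/(16R)$, of absolute value at most $(3m+2)mM$, and is stored exactly in $O(\Lambda)$ bits. Since $\Gamma$ and $\tau$ are powers of two, the values of $h$ and $g_\ell$ are also exact dyadic numbers of $O(\Lambda)$ bits. For each sign vector we store a seed of $O(\Lambda^2)$ bits, at most $2H$ sketch entries, and one value of $g_\ell$. The total is
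\[
O(\Lambda^2)\cdot O(\eta^{-2}\Lambda^7)\cdot O(\Lambda^2)=O(\varepsilon^{-2}\Lambda^{13})\quad\text{bits}.
\]

It remains to represent the Laplace variables. The execution makes at most $2^{O(\Lambda)}$ noisy comparisons. Each involves a fresh Laplace variable whose scale lies between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$, and whose density is therefore at most $2^{O(\Lambda)}$. Generate these variables to $C\Lambda$ bits, for a sufficiently large absolute constant $C$. The resulting execution can be coupled with the exact one so that all comparisons agree, except with probability $\delta/2$. The total failure probability is at most $\delta$.
\end{proof}

\end{document}
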